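\documentclass{amsart}
\usepackage{amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\ED}{EDdegree}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\SSS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\im}{Im}

\title[ED degree of Dupin varieties]{Real Critical Points and the Euclidean Distance Degree of Dupin Varieties}
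\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the distance from a generic real point to an irreducible real variety has only real critical points if and only if the variety is Dupin. We deduce that every compact taut submanifold of $\RR^n$ is a nonsingular real variety whose Euclidean distance degree is the sum of its mod $2$ Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}
To find the point of a real variety $\VV\subseteq\RR^n$ nearest to a data point $y$, one solves the critical equations
$$x\in\VV_\CC^{\reg},\qquad y-x\perp T_x\VV_\CC$$
on the complex Zariski closure $\VV_\CC$. The solutions are the {\em ED critical points} of $y$, and their number for generic $y$ is the {\em Euclidean distance degree} of $\VV$ \cite{DHOST}. Only real solutions matter for the optimization problem, and as a rule many solutions are not real. Let us call $\VV$ {\em totally real} if all ED critical points of a generic $y\in\RR^n$ are real. The basic example is the variety of matrices of bounded rank, where the critical points are read off from the singular value decomposition.

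Drusvyatskiy, Lee, Ottaviani and Thomas \cite[\S 5]{DLOT} drew attention to this property. They proved it for orthogonally invariant matrix varieties whose diagonal restriction is a subspace arrangement, such as the essential variety of computer vision. The transfer principle behind their proof was extended to polar representations by Bik and Draisma \cite{BikD}, and explicit computations cover the orthogonal and unitary groups \cite{BaaD} and the flag and Stiefel manifolds \cite{LLY}. All these arguments use a large symmetry group to bring the data into a normal form.

In this paper we characterize the totally real varieties. Symmetry plays no role, and the answer is visible on an arbitrarily small piece of the variety. A submanifold is {\em Dupin} if each principal curvature is constant along its own curvature directions; see Definition~\ref{def:dupin}. For every irreducible real variety $\VV$, possibly singular and unbounded, we prove
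\begin{equation}\label{eq:star}
\boxed{\VV\text{ is totally real}\iff\VV\text{ is Dupin}.}\tag{$\star$}
\end{equation}
For compact manifolds, the proof also computes the ED degree. Let $M\subseteq\RR^n$ be a compact connected submanifold, and write $\beta(M)$ for the sum of its mod $2$ Betti numbers. A nondegenerate squared distance function on $M$ has at least $\beta(M)$ critical points, and $M$ is {\em taut} if equality always holds. We show that a taut submanifold is a nonsingular irreducible real variety, and that for any compact connected nonsingular real variety $M$,
\begin{equation}\label{eq:starstar}
\boxed{\ED(M)=\beta(M)\iff M\text{ is taut}.}\tag{$\star\star$}
\end{equation}
This has consequences that involve no complex numbers. A compact taut hypersurface is the zero set of a polynomial of degree $\beta(M)$, which generalizes the degree of M\"unzner's equation for an isoparametric hypersurface \cite{Mun}. On any compact taut submanifold, the barycenter of the critical points does not depend on the generic data point.

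Taut and Dupin submanifolds have a long history, surveyed in \cite{CecSurvey}. Taut submanifolds are Dupin \cite{Pin86}. Conversely, compact Dupin submanifolds are taut, by Thorbergsson \cite{Tho} for hypersurfaces with constant multiplicities and by recent work of Wiesendorf \cite{Wie} in general. Kuiper \cite{Kui} asked whether taut submanifolds are algebraic. After work of Cecil, Chi and Jensen \cite{CCJ}, Chi \cite{Chi} showed that each is a connected component of an irreducible real variety, and \cite{Wie} bounds the degree of a Dupin hypersurface by an unspecified function of $n$. These results concern the given real manifold. What we add is control of the rest of its Zariski closure: there are no further real points, and no further critical points, real or complex.

One direction of \eqref{eq:star} is elementary. The difficulty in the other is that the Dupin condition only prevents real critical points from merging in pairs; on its face it says nothing about conjugate pairs that never become real. We exclude those by showing that the Lefschetz thimble of a critical point has no monodromy in mod $2$ intersection cohomology. The thimble of a real critical point is detected by the real locus, and hence so is every thimble.

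Section~\ref{sec:lie} translates the Dupin condition into a statement about quadric cone singularities. Section~\ref{sec:ic} contains two lemmas on intersection cohomology. We prove \eqref{eq:star} in Section~\ref{sec:main} and treat taut submanifolds in Section~\ref{sec:taut}.

\section{Tangent spheres, focal points, and the Dupin condition}\label{sec:lie}
Throughout, $n\ge2$, and $v\cdot w=\sum v_iw_i$ is the bilinear dot product on $\CC^n$. The word {\em generic} means outside a proper algebraic subset; neighborhoods refer to the classical topology. A {\em Nash submanifold} is a smooth semialgebraic submanifold. An example is the set $\VV^{\reg}=\VV\cap\VV_\CC^{\reg}$ of regular points of an irreducible real variety.

Let $M\subseteq\RR^n$ be a Nash submanifold of codimension $c\geq1$. Its unit normal bundle $UM$ has dimension $n-1$. The {\em principal curvatures} at $(x,\nu)\in UM$ are the eigenvalues of the shape operator $A_\nu$ on $T_xM$. On a dense open subset of $UM$ their multiplicities are locally constant, and there they are analytic functions. On that subset the {\em Dupin condition} reads
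\begin{equation}\label{eq:dupin}
d\lambda(v^h)=0\quad\text{whenever}\quad A_\nu v=\lambda v,
\end{equation}
where $v^h$ is the horizontal lift of $v$ for the normal connection. By the Codazzi equation, \eqref{eq:dupin} is automatic for eigenvalues of multiplicity at least two; see e.g.\ \cite[\S1]{Wie}.

\begin{definition}[Dupin variety]\label{def:dupin}
An irreducible real variety $\VV\subsetneq\RR^n$ is {\em Dupin} if \eqref{eq:dupin} holds on some nonempty open subset of $U\VV^{\reg}$. We also count $\RR^n$ as Dupin.
\end{definition}

Until the end of the proof of Theorem~\ref{thm:pos}, we fix a Nash submanifold $M$ and a connected component $O$ of $UM$ such that \eqref{eq:dupin} holds on a nonempty open subset of $O$.

\subsection{The hypersurface of tangent spheres}
We use Lie's model of oriented spheres \cite{CecBook,Pin85}. Equip $W=\CC\oplus\CC^n\oplus\CC\oplus\CC$ with the symmetric bilinear form $\langle\ ,\ \rangle$ whose quadratic form is $(a,y,r,b)\mapsto y\cdot y-r^2-2ab$. Its real signature is $(n+1,2)$. Let $Q\subseteq\PP(W)$ be the quadric of null vectors, of dimension $n+1$. The sphere with center $y$ and signed radius $r$ is the point
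$$[y,r]:=\bigl(1,\,y,\,r,\,\tfrac12(y\cdot y-r^2)\bigr)\in Q.$$
In this chart, the lines of $Q$ are the null affine lines of the flat metric $dy\cdot dy-dr^2$. A direct computation gives
\begin{equation}\label{eq:herm}
\langle z,\bar z\rangle=2\bigl(|\im y|^2-(\im r)^2\bigr)\qquad\text{for } z=[y,r].
\end{equation}
We identify projective subspaces with linear subspaces of $W$. In particular, tangent spaces of subvarieties of $Q$ are subspaces of $W$.

For $(x,\nu)\in O$, the tangent spheres $[x+t\nu,t]$ lie on the line $\ell(x,\nu)\subseteq Q$ spanned by
$$z_0=(1,x,0,\tfrac12x\cdot x)\quad\text{and}\quad z_1=(0,\nu,1,x\cdot\nu).$$
Let $\Lambda$ be the Zariski closure of these lines in the Grassmannian. Since $O$ is a connected Nash manifold, $\Lambda$ is irreducible of dimension $n-1$ \cite[Proposition 8.4.1]{BCR}. Let $N\subseteq Q$ be the union of the lines of $\Lambda$. Both $\Lambda$ and $N$ are defined over $\RR$.

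Consider pairs $(\ell,z)$, where $\ell$ is a smooth point of the normalization of $\Lambda$ and $z$ lies on the corresponding line, which we also call $\ell$. Put $\varphi(\ell,z)=z$. The pair is {\em focal} if $\varphi$ is not an immersion there. Let $L$ be the Zariski open set of those $\ell$ that carry a nonfocal point, and let $B$ be the $\PP^1$-bundle of all pairs over $L$.

The identity $\nu\cdot dx=0$ on $O$ shows that $d\varphi$ takes values in $\ell^\perp$. So $(\ell,z)$ is focal exactly when the induced map $T_\ell L\to\Hom(z,\ell^\perp/\ell)$, between spaces of dimension $n-1$, is singular. The focal pairs therefore form a hypersurface $B^f\subseteq B$, finite over $L$. For $\ell=\ell(x,\nu)$ and $z=az_0+bz_1$, the space $\ell^\perp/\ell$ is the complexification of the Euclidean space $\nu^\perp$, and the map is $a\,dx+b\,d\nu$. Its determinant is $b^{c-1}\prod_i(a-b\lambda_i)$. Thus {\em all focal points of $\ell(x,\nu)$ are real}. It also follows that $O$ maps to $L(\RR)$ by a local homeomorphism and that $N$ is an irreducible hypersurface in $Q$. A generic $z\in N$ lies on only one line of $\Lambda$, namely $(T_zN)^\perp$.

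\subsection{Focal points are vertices of quadric cones}
Call a smooth locally closed subvariety $\Phi\subseteq Q$ {\em nondegenerate} if the form is nondegenerate on $T_p\Phi/p$ for all $p\in\Phi$. If $\Phi$ is irreducible of codimension $m\ge3$, then
$$\Lambda_\Phi:=\{(\ell,p): p\in\Phi,\ p\in\ell\subseteq Q,\ \ell\perp T_p\Phi\}$$
is a bundle of smooth projective quadrics of dimension $m-2$ over $\Phi$. It is smooth and irreducible of dimension $n-1$. The following is a complex version of the classical description of Dupin hypersurfaces as envelopes of spheres. It is the only point at which \eqref{eq:dupin} enters the proof of Theorem~\ref{thm:pos}.

\begin{lemma}[Focal cones]\label{lem:focal}
There are finitely many irreducible nondegenerate $\Phi\subseteq Q$, each of some codimension $m\geq3$, with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item Near each $p\in\Phi$ there are holomorphic coordinates $(s,u)\in\CC^{n+1-m}\times\CC^m$ on $Q$ in which $\Phi=\{u=0\}$ and the lines of $\Lambda_\Phi$ based near $p$ are the rulings of
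$$N_p:=\{(s,u):u\cdot u=0\}.$$
\item The map $(\ell,p)\mapsto\ell$ lifts to a local isomorphism $\Lambda_\Phi\to L$. On a ruling of $N_p$, the points off $\Phi$ are nonfocal.
\item There is a closed algebraic set $Z\subseteq B^f$ of dimension at most $n-2$ such that each pair in $B^f\setminus Z$ comes from one of the $\Lambda_\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B'$ be an irreducible component of $B^f$. It maps finitely onto $L$. Since focal points over $O$ are real, $B'$ contains the complexified graph of a real focal map $p$, defined on an open subset of $O$ where \eqref{eq:dupin} holds. Either $p=\lambda z_0+z_1$ for a principal curvature $\lambda$, or $c\ge2$ and $p=z_0$. In the first case the kernel of $dp$ modulo $\ell$ consists of the lifts $v^h$ of $\lambda$-eigenvectors, and $dp(v^h)=d\lambda(v^h)z_0=0$. In the second case it is the vertical space, on which $dp$ also vanishes. So the image of $dp$ has dimension at most $n-2$ and injects into the positive definite real part of $\ell^\perp/\ell$.

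Consequently, the Zariski closure of $\varphi(B')$ has a dense open subset $\Phi$ that is nondegenerate of codimension $m\ge3$. A generic pair of $B'$ defines a point of $\Lambda_\Phi$. By dimension and irreducibility, such points are dense in $\Lambda_\Phi$. Hence $\Lambda_\Phi$ maps dominantly to $\Lambda$, and the map lifts to the normalization.

For (a), move $p$ into the flat chart by an element of $O(W)$, and use the normal exponential map of $\Phi$ with a holomorphic orthonormal frame of the normal bundle. In these coordinates, the map from pointed lines of $\Lambda_\Phi$ to $Q$ is visibly an immersion at points near the vertex and distinct from it. Therefore $\Lambda_\Phi\to\Lambda$ is an immersion. It parametrizes smooth branches of $\Lambda$, which gives (b). The image of $\Lambda_\Phi$ in $B$ contains a dense open subset of $B'$, and $\dim B'=n-1$, which gives (c).
\end{proof}

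\subsection{A generic hyperplane section}\label{subsec:section}
The singularities of the Zariski closure of $M$ may be complicated, so we pass to a generic Lie transform. Choose a generic real vector $e$ with $\langle e,e\rangle<0$ and put $\Pi=\PP(e^\perp)$. The real points of $Q\cap\Pi$ form a round $n$-sphere $\mathbb S$. The hyperplanes of $\Pi$ are parametrized by $P=\PP(W/\CC e)\cong\PP^{n+1}$. The projection
$$\pi\colon Q\to P,\qquad \pi(z)=z^\perp\cap\Pi,$$
is a double cover ramified along $Q\cap\Pi$. Its deck transformation is the reflection $\iota$ in $e$. Put $\psi=\pi\circ\varphi\colon B\to P$.

For $\ell\not\subseteq\Pi$, let $\xi(\ell)$ be the point $\ell\cap\Pi$. Define
$$L_1=\{\ell\in L:\ell\not\subseteq\Pi,\ (\ell,\xi(\ell))\notin Z\},\qquad L_0=\{\ell\in L_1:(\ell,\xi(\ell))\notin B^f\}.$$
As $e$ is generic, $\Pi$ is transverse to every $\Phi$ and $L_0$ is dense. Moreover,
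\begin{equation}\label{eq:codim}
L\setminus L_1\text{ has codimension at least two in }L,
\end{equation}
since containing a line imposes two conditions on $\Pi$, and $Z\cap\varphi^{-1}(\Pi)$ has dimension at most $n-3$.

The map $\xi$ is an immersion on $L_0$. Let $X$ be the normalization of the Zariski closure of $\xi(L_0)$. It is an irreducible projective variety of dimension $k:=n-1$, defined over $\RR$, and $X(\RR)$ maps to $\mathbb S$. We also write $\xi$ for the lift $L_1\to X$. For an analytic set $G\subseteq\Pi$, let $\Con(G)\subseteq G\times P$ be the closure of the set of pairs $(v,H)$ with $v\in G^{\reg}$ and $T_vG\subseteq H$.

\begin{lemma}[Local models]\label{lem:model}
Let $b=(\ell,z)$ be a nonfocal pair with $\ell\in L_1$.
\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item The map $\psi$ is an immersion at $b$.
\item A neighborhood of $\xi(\ell)$ in $X$ maps isomorphically onto an analytic set $G\subseteq\Pi$ that is either smooth or the product of a manifold and a quadric cone of rank at least three.
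\item The germ of $\Con(G)$ at $(\xi(\ell),\psi(b))$ lies in the image of every neighborhood of $b$ under $(\ell',z')\mapsto(\xi(\ell'),\pi(z'))$.
\item If $\ell\in L_0$, then $G$ is smooth and $\psi(b)$ is tangent to $G$ at $\xi(\ell)$ with nondegenerate Hessian.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $d\pi$ is zero or is the direction of $e$, and $e\notin\ell^\perp$. This proves (a). If $\ell\in L_0$, then $\xi$ parametrizes a smooth branch $G$. Its tangent space at $\xi(\ell')$ is $\ell'^\perp\cap e^\perp$, so its tangent hyperplanes there are the points of $\pi(\ell')$. By (a) and a dimension count, the map in (c) is then a local isomorphism onto $\Con(G)$, and $\Con(G)\to P$ is an immersion at our point. The last property is equivalent to nondegeneracy of the Hessian. This proves everything when $\ell\in L_0$.

Otherwise $p=\xi(\ell)$ is focal and $(\ell,p)$ comes from some $\Lambda_\Phi$. Put $G=N_p\cap\Pi$. By transversality, the equation of $\Pi$ can be solved for one of the coordinates $s$, so $G$ has the form in (b). In particular it is normal and irreducible. It contains $\xi(\ell')$ for all $\ell'$ near $\ell$, and hence is the branch of $X$ at $\xi(\ell)$.

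For (c), suppose $(v_j,H_j)\to(p,\pi(z))$, with $H_j$ tangent to $G$ at a regular point $v_j$. If $\ell_j$ is the ruling through $v_j$, then $T_{v_j}G=\ell_j^\perp\cap e^\perp$, so $H_j=\pi(z_j)$ with $z_j\in\ell_j$. Since $\Lambda_\Phi\to\Phi$ is proper, we may assume that $\ell_j$ converges in $\Lambda_\Phi$ to a line $\ell''$ based at $p$, and that $z_j\to z''\in\{z,\iota z\}$. As $z$ is nonfocal, $z\ne p$, and so $z\notin\Pi$. If $z''=\iota z$, then both $z$ and $\iota z$ are orthogonal to $T_p\Phi$. So is $e$, contradicting transversality. Hence $z''=z$ and $\ell''=\ell$. Thus $(\ell_j,z_j)\to b$ and $v_j=\xi(\ell_j)$ for large $j$.
\end{proof}

\section{Intersection cohomology modulo two}\label{sec:ic}
All sheaves and homology groups have coefficients in $\FF=\mathbb Z/2$. We write $K$ for the middle perversity intersection complex \cite{GM}, normalized to be $\FF$ in degree $0$ on the regular locus. We write $\SSS$ for the microsupport of \cite{KS}.

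\subsection{Quadric cones}
Our first lemma says that $K$ does not see the singularities in Lemma~\ref{lem:model}. For cones of odd rank this is false with rational coefficients. Such dependence on the characteristic is well known; see \cite{VW}.

\begin{lemma}[Microsupport on a cone]\label{lem:cone}
If $G$ is as in Lemma~\ref{lem:model}(b), then $\SSS(K|_G)$ is the closure of the conormal bundle of $G^{\reg}$.
\end{lemma}

\begin{proof}
It suffices to treat $G=\{u\in\CC^m:u\cdot u=0\}$. The only other possible component of the microsupport is the cotangent space at $0$. It is absent if the vanishing cycles of $K$ for a generic linear form are zero \cite[\S\S8.5--8.6]{KS}. By symmetry we may take the form $u_m$.

Taking normalized real and imaginary parts retracts $G\setminus\{0\}$ onto the Stiefel manifold $V_2(\RR^m)$. The stalk of $K$ at $0$ is the cohomology of this manifold in degrees at most $m-2$. The Milnor fiber $\{u_m=i\varepsilon\}$ retracts onto the sphere on which $u_1,\dots,u_{m-1}$ are real, and this is a fiber of the unit tangent bundle $V_2(\RR^m)\to S^{m-1}$. The Euler class of that bundle vanishes mod $2$. By the Gysin sequence, the restriction from the stalk to the cohomology of the fiber $S^{m-2}$ is an isomorphism, as required.
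\end{proof}

\subsection{Real points}
A smooth real point $x$ of $X$ has a neighborhood $\RR^k$ in $X(\RR)$. The generator of $H^k_c(\RR^k)$ defines a class
$$[x]\in H^k(X(\RR),K).$$
If $X$ were smooth, this class would obviously be nonzero. In general we use Smith theory. The argument is a sheaf version of Arnold's lemma \cite{Arn}, which computes the intersection of a cycle with the real locus from its intersection with the conjugate cycle. Equivariant localization was applied to the intersection homology of real varieties in \cite{vH}.

\begin{lemma}[Real points are detected]\label{lem:smith}
For every smooth real point $x$ of $X$, we have $[x]\ne0$.
\end{lemma}

\begin{proof}
Let $\kappa$ be complex conjugation, let $\Gamma=\{1,\kappa\}$, and let $\omega$ denote the dualizing complex. For a complex of sheaves $C$, the complex $\mathrm{Sq}(C)=C\otimes\kappa^*C$ is $\Gamma$-equivariant by exchange of the factors. This is Steenrod's construction; compare \cite{Lon}. It preserves quasi-isomorphisms, and so defines a functor to the equivariant derived category. The functor is not additive. But it sends the zero object to zero, and hence zero morphisms to zero.

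Since $K[k]$ is a simple self-dual perverse sheaf and $\kappa^*K\cong K$, the groups
$$\mathrm{Ext}^j(\mathrm{Sq}(K),\omega[-2k])=\mathrm{Ext}^j(K,K)$$
vanish for $j<0$ and equal $\FF$ for $j=0$. By the Hochschild--Serre spectral sequence, the intersection pairing lifts to an equivariant morphism $\mu\colon\mathrm{Sq}(K)\to\omega[-2k]$.

In real local coordinates at $x$, let $\Theta$ be a small open disc in $e^{i\pi/4}\RR^k$. It meets each of $X(\RR)$ and $\kappa\Theta$ only at $x$, transversally. Choose an invariant open neighborhood $U$ of $X(\RR)$ in which $\Theta$ is closed. The Thom class of $\Theta$ gives morphisms on $U$
$$\FF_U[-k]\to\FF_\Theta[-k]\to K,$$
whose composite is a class in $H^k(U,K)$ restricting to $[x]$. Suppose $[x]=0$. After shrinking $U$, the composite is zero. Applying $\mathrm{Sq}$ and then $\mu$, we see that
$$\FF_U\to\FF_{\{x\}}\to\omega_U$$
is equivariantly zero. The second arrow is nonzero, because $\Theta$ and $\kappa\Theta$ have intersection number one. So the class of the fixed point $x$ vanishes in $H^0_\Gamma(U,\omega_U)$.

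Write $H^*_\Gamma(\mathrm{pt})=\FF[\theta]$. The product of $\theta^2$ with the class of $x$ is nonzero in $H^2_\Gamma(X(\RR),\omega_{X(\RR)})$, since $X(\RR)$ is compact and the pushforward to a point is $\theta^2$. The kernel of the map from this group to $H^2_\Gamma(U,\omega_U)$ is a quotient of $H^1_\Gamma(U\setminus X(\RR),\omega)$. The latter is the Borel--Moore homology of the free quotient $(U\setminus X(\RR))/\Gamma$ in degree $-1$, which is zero. This is a contradiction.
\end{proof}

\section{ED critical points of a Dupin variety}\label{sec:main}
Both of our main results come from the following theorem.

\begin{theorem}[Positivity and connectedness]\label{thm:pos}
In the setting of Section~\ref{sec:lie}:
\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item every $z\in N$ satisfies $\langle z,\bar z\rangle\ge0$;
\item the points $\xi(\ell)$, for $\ell\in L_0(\RR)$, lie in one connected component of $X(\RR)$.
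\end{enumerate}
\end{theorem}

We first put the groups $H^k(X\setminus H,K)$ into a family. Let $j$ be the inclusion into $X\times P$ of the set of pairs $(v,H)$ such that the image of $v$ in $\Pi$ is not on $H$. For an open set $\Omega\subseteq X$, define
$$\cF=Rj_*j^*\pr_1^*K,\qquad\cA=R^k\pr_{2*}\cF,\qquad\cA_\Omega=R^k\pr_{2*}(\cF\otimes\FF_{\Omega\times P}).$$
For $\Omega'\subseteq\Omega$ there are natural maps $\cA_{\Omega'}\to\cA_\Omega\to\cA$. The sheaf $\cA$ is constructible, so it is locally constant with finite stalks on a dense Zariski open set $P^\circ\subseteq P\setminus\pi(N)$. We need three lemmas.

\begin{lemma}[Local constancy]\label{lem:local}
Let $b$ and $G$ be as in Lemma~\ref{lem:model}. Let $\Delta$ be the smooth hypersurface germ at $H_0=\psi(b)$ parametrized by $\psi$ near $b$. If $\Omega$ is the intersection of $G$ with a sufficiently small ball around $\xi(\ell)$, then $H_0$ has a neighborhood $U$ such that $\cA_\Omega$ is locally constant on $U\setminus\Delta$.
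\end{lemma}

\begin{proof}
Let $h(v,H)=0$ be the incidence relation in affine charts, and let $\rho$ be the Hermitian squared distance from $\xi(\ell)$. Identify holomorphic covectors with their real parts. By Lemma~\ref{lem:model}(a,c), we may assume that $\xi(\ell)$ is the only point $v\in\overline\Omega$ with $(v,H_0)\in\Con(G)$, and then that $\Con(G)\cap(\overline\Omega\times U)$ projects into $\Delta$. For $v\in\overline\Omega$ and $H\in U$, consider relations
\begin{equation}\label{eq:rel}
\eta+a\,d_vh+t\,d\rho=0,\qquad\eta\in\SSS(K)_v,\ a\in\CC,\ t\in\RR,
\end{equation}
in which $a=0$ unless $v\in H$, and $t=0$ unless $v\in\partial\Omega$.

We claim that $a=t=0$ when $v\in\partial\Omega$. First let $H=H_0$. Take a Whitney stratification of $G$ compatible with $G\cap H_0$. The covectors $\eta$ and $a\,d_vh$ vanish on the stratum through $v$, while small spheres are transverse to all strata. So $t=0$. By Lemma~\ref{lem:cone}, $a\ne0$ would now give $(v,H_0)\in\Con(G)$, which is excluded. Normalizing $|a|+|t|=1$ and using compactness of $\partial\Omega$, we obtain the claim for all $H$ in a small $U$.

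Since $d_Hh\neq0$, the noncharacteristic estimates \cite[Proposition 5.4.14]{KS} apply to $\cF$. By the claim they also apply to $\cF\otimes\FF_{\Omega\times U}$. They show that the microsupport of the latter consists of covectors
$$(\eta+a\,d_vh+t\,d\rho,\ a\,d_Hh)$$
with $\eta,a,t$ as above. By \cite[Proposition 5.4.4]{KS}, a nonzero covector at $H$ in the microsupport of the direct image requires a relation \eqref{eq:rel} with $a\ne0$. Then $v\in\Omega$, so $(v,H)\in\Con(G)$ by Lemma~\ref{lem:cone}, and $H\in\Delta$. Off $\Delta$ the microsupport lies in the zero section, which gives local constancy \cite[Proposition 5.4.5]{KS}.
\end{proof}

\begin{lemma}[A criterion for being unramified]\label{lem:etale}
Let $q\colon(Y,y)\to(\CC^d,0)$ be a finite map from a normal analytic germ of dimension $d\ge3$. Let $D\subseteq(\CC^d,0)$ be an irreducible hypersurface germ with a holomorphic lift $\gamma\colon(D,0)\to(Y,y)$. Suppose $q$ is a local isomorphism at $\gamma(z)$ for all $z\in D$ outside an analytic subset of dimension at most $d-3$. Then $q$ is an isomorphism.
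\end{lemma}

\begin{proof}
We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}: the zero set of one function on an irreducible germ of dimension $d$ is not a union of two proper closed subsets meeting in dimension less than $d-2$. The set $\gamma(D)$ is an irreducible component of $q^{-1}(D)$. The other components meet it only at points where $q$ is not a local isomorphism, so there are no other components. A generic point of $D$ therefore has a single preimage, at which $q$ is a local isomorphism. Hence $q$ has degree one.
\end{proof}

Now let $B_0$ be the set of nonfocal pairs over $L_0$, and let $b=(\ell,z)\in B_0$. By Lemma~\ref{lem:model}(d), $\Omega$ is a Milnor ball for a nondegenerate critical point. For $H\notin\Delta$ near $\psi(b)$, Poincar\'e duality identifies the stalk of $\cA_\Omega$ at $H$ with
$$H_k(\Omega,\Omega\cap H)\cong\FF.$$
The generator is the {\em Lefschetz thimble} \cite[\S5]{Lam}. In coordinates where $H\cap\Omega=\{w\cdot w=\varepsilon\}$, this is the disc $\sqrt\varepsilon\,\{w\in\RR^k:|w|\le1\}$. The nonzero elements of the stalks form a section of $\cA_\Omega$ over $U\setminus\Delta$. Let $\tau_b$ be its image in $\cA$. The germ of $\tau_b$ at $\psi(b)$ does not depend on $\Omega$. By the Morse lemma with parameters, $\tau_{b'}$ agrees with $\tau_b$ near $\psi(b')$ whenever $b'$ is close to $b$.

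\begin{lemma}[Thimbles have no monodromy]\label{lem:global}
There is a section $\tau$ of $\cA$ over $P^\circ$ that agrees with $\tau_b$ near $\psi(b)$ for every $b\in B_0$.
\end{lemma}

\begin{proof}
Since $B_0$ is connected, all the $\tau_b$ take values in one connected component of the total space of the local system $\cA|_{P^\circ}$. This component is a finite cover of $P^\circ$. By the Riemann existence theorem it extends to a finite morphism
$$q\colon Y\to P$$
from an irreducible normal projective variety. We must show that $q$ has degree one.

Each $\tau_b$ extends to a holomorphic section of $q$ over a full neighborhood of $\psi(b)$. Setting $\tilde\psi(b)=\tau_b(\psi(b))$ defines a holomorphic lift of $\psi$ on $B_0$. As $q$ is finite and $B$ is smooth, it extends to $\tilde\psi\colon B\to Y$. Call $b\in B$ {\em unramified} if $q$ is a local isomorphism at $\tilde\psi(b)$. Since $Y$ is normal, this holds as soon as a local section of $q$ passes through $\tilde\psi(b)$.

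\smallskip
{\em Step 1: a nonfocal pair $b$ over $L_1$ is unramified.}
Take $\Omega$ and $U$ from Lemma~\ref{lem:local}, with $U$ a polydisc in which $\Delta$ is a coordinate hyperplane. Choose $b'\in B_0$ near $b$ and a small polydisc $U'\subseteq U$ centered at $\psi(b')\in\Delta$. A Milnor ball for $b'$ lies in $\Omega$, so $\tau_{b'}$ comes from a section of $\cA_\Omega$ over $U'\setminus\Delta$. The inclusion $U'\setminus\Delta\subseteq U\setminus\Delta$ is a homotopy equivalence. By Lemma~\ref{lem:local}, the section extends to $U\setminus\Delta$, and so defines a section $s$ of $q$ over $U$. The maps $s\circ\psi$ and $\tilde\psi$ agree near $b'$, and hence at $b$ by analytic continuation.

\smallskip
{\em Step 2: a focal pair $b=(\ell,p)\notin Z$ with $p\notin\Pi$ is unramified.}
Use $\pi$ to identify neighborhoods of $p$ and $\pi(p)$. A point $z\in N_p\setminus\Phi$ lies on a unique ruling $\ell_z$, and $\gamma(z)=\tilde\psi(\ell_z,z)$ is a holomorphic lift of $N_p\setminus\Phi$ to $Y$. Since $N_p$ is normal, $\gamma$ extends to $N_p$. Continuity along $\ell$ gives $\gamma(p)=\tilde\psi(b)$. By Step~1, $q$ is a local isomorphism at $\gamma(z)$ unless $z\in\Phi$ or $\ell_z\notin L_1$. By Lemma~\ref{lem:focal} and \eqref{eq:codim}, these exceptions have dimension at most $n-2$. Now apply Lemma~\ref{lem:etale} with $d=n+1$.

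\smallskip
{\em Step 3: the degree is one.}
Choose $\ell\in L_0$ outside the projection of $Z$. By Steps 1 and 2, every pair $(\ell,z)$ is unramified. Their images under $\tilde\psi$ thus form an open and closed subset of $q^{-1}(\pi(\ell))$, mapped bijectively onto the line $\pi(\ell)$. But the preimage of any line under a surjective morphism from an irreducible projective variety to a projective space is connected \cite[Theorem 3.3.3]{Laz}. So each point of $\pi(\ell)$ has one preimage, at which $q$ is a local isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Choose real affine coordinates $v$ on $\Pi$ in which $\mathbb S$ is the unit sphere of $\RR^{n+1}$. Let $T\subseteq P$ be the open set of complex hyperplanes that miss $\mathbb S$. The real affine points of a complex hyperplane form an affine space that is empty or has dimension at least $n-1\ge1$. So a member of $T$ misses the whole unit ball. It has an equation $1+a\cdot v=0$, and shrinking $a$ to $0$ shows that $T$ is connected. Hence so is $T\cap P^\circ$.

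On $X(\RR)\times T$ the complex $\cF$ is the pullback of $K$. Restriction therefore maps $\cA|_T$ to the constant sheaf with stalk $H^k(X(\RR),K)$. The section $\tau$ of Lemma~\ref{lem:global} restricts to a single class
$$\alpha\in H^k(X(\RR),K),$$
which we compute in two ways.

First take $\ell\in L_0(\RR)$; such points exist because $O$ is Zariski dense in $L$. Put $x=\xi(\ell)$ and $b=(\ell,x)\in B_0$. The hyperplane $\psi(b)$ is tangent to $\mathbb S$ at $x$. Its equation $1-x\cdot v$ equals $\frac12(v-x)\cdot(v-x)$ on $Q\cap\Pi$, and so equals $w\cdot w$ in suitable real local coordinates $w$ on $X$. For small $\varepsilon>0$, the hyperplane $1-x\cdot v=-\varepsilon$ lies in $T$. Its thimble is a disc in $i\RR^k$, meeting $X(\RR)$ transversally at $x$ alone. The restriction of $\tau_b$ to $X(\RR)$ is thus $[x]$ at this hyperplane and at all nearby ones. By Lemma~\ref{lem:smith},
$$\alpha=[\xi(\ell)]\neq0\qquad\text{for all }\ell\in L_0(\RR).$$
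Nonzero classes supported on different components of $X(\RR)$ are distinct, so (b) follows.

Now suppose that $\langle z,\bar z\rangle<0$ for some $z\in N$. The condition is open, so we may assume $z=\varphi(b)$ with $b=(\ell,z)\in B_0$. The real and imaginary parts of the null vector $z$ span a negative definite plane. Its orthogonal complement is positive definite, so no real null vector is orthogonal to $z$. That is, $\psi(b)\in T$. The point $\xi(\ell)$ lies on $\psi(b)$, and so is not real. We may then choose the Milnor ball for $b$ disjoint from $X(\RR)$, which gives $\alpha=0$. This contradiction proves (a).
\end{proof}

We can now prove \eqref{eq:star}, together with two further equivalent conditions. The {\em focal set} of a submanifold of $\RR^n$ is the set of critical values of the endpoint map $(x,w)\mapsto x+w$ on its real normal bundle. Condition (d) below is an analogue of Bendixson's bound on the imaginary parts of the eigenvalues of a matrix.

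\begin{theorem}[Reality of ED critical points]\label{thm:main}
For an irreducible real variety $\VV\subsetneq\RR^n$, the following are equivalent.
\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item $\VV$ is totally real.
\item $\VV$ is Dupin.
\item The focal set of $\VV^{\reg}$ has dimension at most $n-2$.
\item Every ED critical point $x$ of every $y\in\CC^n$ satisfies
$$\bigl|\im\sqrt{(y-x)\cdot(y-x)}\,\bigr|\le|\im y|.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (b). Apply Section~\ref{sec:lie} to $M=\VV^{\reg}$ and a suitable component $O$. The complex normal bundle $\mathcal E$ of $\VV_\CC^{\reg}$ is irreducible of dimension $n$. Consider the pairs $(x,w)\in\mathcal E$ such that
\begin{equation}\label{eq:inN}
[x+w,r]\in N\quad\text{for some }r\text{ with }r^2=w\cdot w.
\end{equation}
They form a Zariski closed set. It contains the real open set of all $(x,t\nu)$ with $(x,\nu)\in O$ and $t\ne0$, so it is all of $\mathcal E$. Theorem~\ref{thm:pos}(a) and \eqref{eq:herm} now give (d).

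Assume (d). Near a generic real data point, each ED critical point is a holomorphic function $x(y)$. By criticality, the function $\delta(y)=(y-x(y))\cdot(y-x(y))$ satisfies
\begin{equation}\label{eq:grad}
x(y)=y-\tfrac12\nabla\delta(y).
\end{equation}
By (d), $\delta$ is real for real $y$. Hence so is $x(y)$, and (a) holds.

Next suppose that \eqref{eq:dupin} fails at some point where the multiplicities are locally constant. The offending eigenvalue $\lambda$ is simple and nonconstant, so we may move the point to have $\lambda\neq0$. Near $t=1/\lambda$, the Jacobian of the endpoint map at $(x,t\nu)$ is a unit times $1-t\lambda$. At $t=1/\lambda$ its kernel is spanned by $v^h$, and the Jacobian has nonzero derivative in that direction. The map therefore has a fold: in real analytic coordinates it is $(w_1,\dots,w_n)\mapsto(w_1^2,w_2,\dots,w_n)$. Its critical values fill a hypersurface, and the real points on one side have nonreal preimages in $\mathcal E$. So both (a) and (c) fail.

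Thus each of (a) and (c) implies that \eqref{eq:dupin} holds wherever the multiplicities are locally constant. This implies (b). It also implies (c), because the focal maps $x+\nu/\lambda$ then have rank at most $n-2$, and the remaining part of $U\VV^{\reg}$ has dimension at most $n-2$.
\end{proof}

We return to the matrix varieties of \cite{DLOT}. Let $n\le t$, let $\sigma\colon\RR^{n\times t}\to\RR^n$ be the singular value map, and let $S\subseteq\RR^n$ be a variety invariant under signed permutations.

\begin{corollary}[Orthogonally invariant varieties]\label{cor:matrix}
The variety $\sigma^{-1}(S)$ is totally real if and only if every irreducible component of $S$ is Dupin. For $n=2$ and $S\ne\RR^2$, this means that $S$ is a union of points, lines and circles.
\end{corollary}

\begin{proof}
By \cite[Theorem 4.11]{DLOT}, the ED critical points of a generic $U\Diag(y)V^\top$ are the matrices $U\Diag(x)V^\top$, where $x$ runs over the ED critical points of $y$ on $S$. For real data we may take $U$ and $V$ real. So $\sigma^{-1}(S)$ is totally real exactly when $S$ is. The ED critical points of a generic $y$ on $S$ are those on its irreducible components, and Theorem~\ref{thm:main} applies. A Dupin plane curve has constant curvature.
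\end{proof}

\begin{example}
An irreducible real hypersurface with no simple principal curvature on some open set of regular points is totally real, by the Codazzi equation. Pinkall \cite{Pin85} constructed Dupin hypersurfaces with any prescribed multiplicities. They are algebraic \cite{CCJ}, and by Theorem~\ref{thm:main} their Zariski closures are totally real. Since inversions and tubes preserve the Dupin condition \cite{CecBook}, they preserve total reality as well.
\end{example}

\section{Taut submanifolds}\label{sec:taut}
Let $M\subseteq\RR^n$ be a compact connected smooth taut submanifold, and put $\beta=\beta(M)$. We use two known facts: $M$ satisfies \eqref{eq:dupin} \cite{Pin86}, and $M$ is a Nash submanifold (\cite{Chi}, or \cite[Theorem A]{Wie}). So the preceding sections apply, and $O$ is now compact. If $M$ has codimension at least two, then $O=UM$. If $M$ is a hypersurface, then $O$ is given by one of its two unit normal fields.

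\begin{lemma}[Real tangent spheres]\label{lem:realN}
Every real point of $N$ lies on a line $\ell(x,\nu)$ with $(x,\nu)\in O$.
\end{lemma}

\begin{proof}
The hyperplane orthogonal to $e_0=(0,0,1,-\varepsilon)$ meets $\ell(x,\nu)$ in $[x+\varepsilon\nu,\varepsilon]$. For small $\varepsilon>0$ this point is nonfocal for all $(x,\nu)\in O$. Choose the generic vector $e$ of Section~\ref{subsec:section} close to $e_0$, so that $O$ maps into $L_0(\RR)$. We may also assume $\iota\Lambda\ne\Lambda$. Otherwise $\Lambda$ would be invariant under all reflections, and would contain the whole $(2n-1)$-dimensional family of lines of $Q$.

The map $\xi\colon O\to X(\RR)$ is a local homeomorphism from a compact connected space, so its image is a connected component. By Theorem~\ref{thm:pos}(b), for each $\ell\in L_0(\RR)$ there is an $\ell'$ coming from $O$ with $\xi(\ell)=\xi(\ell')$ in $X$. Comparing the tangent hyperplanes of this branch gives $\pi(\ell)=\pi(\ell')$. So $\ell=\ell'$ or $\ell=\iota\ell'$ as lines, and the second case occurs only in the proper subvariety $\Lambda\cap\iota\Lambda$. Thus a generic real line of $\Lambda$ comes from $O$. A generic real point of $N$ lies on a unique line of $\Lambda$, which is generic and real. This proves the lemma for generic real points.

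Since $O$ is compact, it remains to see that these are dense in $N(\RR)$. Move a given real point to $[0,0]$ by an element of $O(n+1,2)$; this preserves the inequality of Theorem~\ref{thm:pos}(a). Let $g(y,r)=0$ be the equation of the transformed hypersurface. By \eqref{eq:herm}, for every real $y$ the polynomial $g(y,\cdot)$ has only real zeros, and in particular is not identically zero. For generic real $y$ near $0$ it therefore has a real zero $r$ near $0$. The point $[y,r]$ then avoids any prescribed subvariety of dimension less than $n$.
\end{proof}

For generic $y\in\RR^n$, let $x_1(y),\dots,x_\beta(y)$ be the critical points on $M$ of the squared distance from $y$. The next theorem shows that their critical values are exactly the roots of the ED polynomial of Ottaviani and Sodomaco \cite{OS}.

\begin{theorem}[ED degree of a taut submanifold]\label{thm:taut}
Let $M\subseteq\RR^n$ be a compact connected taut submanifold.
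\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item The product
$$\chi(y,r)=\prod_{j=1}^{\beta}\bigl(r^2-|y-x_j(y)|^2\bigr)$$
is a polynomial in $(y,r)$, with leading form $(r^2-y\cdot y)^\beta$.
\item $M$ is an irreducible real variety, all of its points are regular points of $M_\CC$, and $\ED(M)=\beta$.
\item If $M$ is a hypersurface, then it is the real zero set of a polynomial of degree $\beta$ whose gradient does not vanish on $M$.
\end{enumerate}
Conversely, if the real Zariski closure of a compact connected Nash submanifold $M$ has ED degree $\beta(M)$, then $M$ is taut.
\end{theorem}

\begin{proof}
Since $\dim Q\ge3$, the hypersurface $N$ is cut out of $Q$, with multiplicity one, by a form $F$ of some degree $d$. The point $(0,0,0,1)$ is on no line $\ell(x,\nu)$, so $F$ does not vanish there by Lemma~\ref{lem:realN}. After scaling, the irreducible polynomial $f(y,r)=F([y,r])$ therefore has leading form $(r^2-y\cdot y)^d$.

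For generic real $y$, the $2d$ roots of $f(y,\cdot)$ are distinct, and they are real by Theorem~\ref{thm:pos}(a). By Lemma~\ref{lem:realN} and uniqueness of the line through a generic point of $N$, they correspond bijectively to the pairs $(x,\nu)\in O$ with $y-x\in\RR\nu$. In codimension at least two, each $x_j$ occurs with both signs of $\nu$, so $d=\beta$ and $\chi=f$. For a hypersurface, each $x_j$ occurs once, so $2d=\beta$ and $\chi(y,r)=f(y,r)f(y,-r)$. This proves (a).

Let $\VV$ be the real Zariski closure of $M$. It is irreducible of the same dimension as $M$. For generic real $y$, the points $x_j(y)$ are regular, and so are ED critical points. Conversely, let $x(y)$ be any branch of ED critical points. By \eqref{eq:inN}, its squared distance function is a root of $\chi$ as a polynomial in $r^2$. Locally it thus equals some $|y-x_j(y)|^2$, and \eqref{eq:grad} gives $x(y)=x_j(y)$. Hence $\ED(\VV)=\beta$.

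Taking $w=0$ in \eqref{eq:inN} shows that $\chi(\cdot,0)$ vanishes on $\VV_\CC$. But $|\chi(y,0)|\ge\mathrm{dist}(y,M)^{2\beta}$ for generic real $y$, and by continuity for all real $y$. Hence $\VV=M$.

Fix $x_0\in M$ and let $\delta(y)=\mathrm{dist}(y,M)^2$, which is analytic near $x_0$. By the tubular neighborhood theorem, for generic real $y$ near $x_0$ all but one of the numbers $|y-x_j(y)|$ are bounded away from zero. So $r^2=0$ is a simple root of $\chi(x_0,\cdot)$ as a polynomial in $r^2$. For complex $y$ near $x_0$, the only small root is then the holomorphic extension of $\delta$. Let $x$ be a generic point of $M_\CC$ near $x_0$. Its tangent space is nondegenerate, so the endpoint map is a local isomorphism at $(x,0)$. This gives a branch of ED critical points with value $x$ at $y=x$, whose squared distance function must be $\delta$. By \eqref{eq:grad}, $x$ is a value of the complexified nearest point projection $y-\frac12\nabla\delta(y)$. So $x$ lies on the local complexification of the manifold $M$. Thus $M_\CC$ is a complex manifold near $x_0$, and (b) is proved.

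For (c), take the polynomial $f(y,0)$, whose square is $\chi(y,0)$. Near $M$ it is the signed distance function times a nonvanishing factor.

For the converse, a generic squared distance function has at most $\beta(M)$ critical points on $M$, and hence exactly that many. The count is locally constant among nondegenerate functions, so $M$ is taut.
\end{proof}

For the manifold of rank one orthogonal projections, the critical points of a symmetric matrix are its spectral projections. They sum to the identity, and the critical values of the height function are the roots of the characteristic polynomial. Both facts extend to all taut submanifolds.

\begin{corollary}[Barycenter and hyperbolicity]\label{cor:bary}
Let $M\subseteq\RR^n$ be compact, connected and taut. Then $x_1(y)+\dots+x_\beta(y)$ does not depend on the generic point $y$. If $M$ lies in the unit sphere, then
$$\prod_{j=1}^\beta\bigl(t-y\cdot x_j(y)\bigr)$$
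is a homogeneous polynomial in $(t,y)$ of degree $\beta$. It is hyperbolic with respect to $(1,0)$, and its closed hyperbolicity cone is $\{(t,y):t\ge\max_{x\in M}y\cdot x\}$.
\end{corollary}

\begin{proof}
The coefficient of $r^{2\beta-2}$ in Theorem~\ref{thm:taut}(a) shows that $\sum_j|y-x_j(y)|^2-\beta|y|^2$ is an affine function of $y$. By \eqref{eq:grad}, its gradient is $-2\sum_jx_j(y)$. For the second claim, substitute $r^2=y\cdot y+1-2t$ in $\chi$. The resulting polynomial is homogeneous because scaling $y$ does not change the critical points. Its roots in $t$ are real for real $y$, and the largest is $\max_{x\in M}y\cdot x$.
\end{proof}

\begin{example}
The table lists some taut submanifolds and the ED degrees given by Theorem~\ref{thm:taut}. A Dupin hypersurface is {\em proper} if the number $g$ of distinct principal curvatures is constant.

\begin{center}
\begin{tabular}{|l|c|}
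\hline
taut submanifold & ED degree\\
\hline
orthonormal $p$-frames in $\RR^m$, $p<m$ & $2^p$\\
\hline
compact proper Dupin hypersurface & $2g$\\
\hline
focal manifold of an isoparametric hypersurface in a sphere & $g$\\
\hline
thin tube around a taut $M$ of codimension at least two & $2\beta(M)$\\
\hline
orbit $M$ of a taut representation of a connected compact group & $\beta(M)$\\
\hline
\end{tabular}
\end{center}

The first row agrees with \cite{LLY}. Tautness and the Betti numbers in the next three rows come from \cite{Tho}, \cite{Mun} and \cite{Pin86}; see also \cite{CecSurvey}. Since $g\in\{1,2,3,4,6\}$ \cite{Tho}, a compact connected proper Dupin hypersurface has ED degree at most $12$ and an equation of degree at most $12$, in every dimension. This includes the examples of \cite{PT,MO}, which are not Lie equivalent to isoparametric hypersurfaces. The last row includes the nonpolar taut representations of Gorodski and Thorbergsson \cite{GT}, to which the transfer principle of \cite{BikD} does not apply.
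\end{example}

\begin{remark}
The points of $Q(\RR)$ with $r=0$ form the conformal sphere $\RR^n\cup\{\infty\}$. Restricting $F$ to them shows that a compact connected taut hypersurface of $S^n\subseteq\RR^{n+1}$ is cut out of the sphere by a polynomial of degree $\beta/2$. For an isoparametric hypersurface this is the degree $g$ of the Cartan--M\"unzner polynomial \cite{Mun}. For singular Dupin varieties, such as the rank varieties, Theorem~\ref{thm:main} still identifies the ED degree with a count of real critical points. We do not know a formula for that count as simple as \eqref{eq:starstar}.
\end{remark}

\end{document}
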